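\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathcal E}
\def\V{\mathcal V}
\def\N{\mathcal N}
\def\sA{\mathsf A}
\def\sB{\mathsf B}
\def\ba{\mathbf a}
\def\bb{\mathbf b}
\def\Id{\mathrm{Id}}

\begin{document}

\title[Interval exchange maps with large Diophantine exponents]{Cohomological equation and linearization of interval exchange maps with large Diophantine exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the cohomological equation and the local linearization problem for interval exchange maps under a condition, expressed with the Hodge norm, which allows arbitrarily large Diophantine exponents. The threshold in this condition is sharp: on it lies a map of bounded type whose cohomological equation has infinitely many obstructions. The same example shows that the theorems of Forni, Marmi and Matheus do not extend to their classes $DC(\eta,\theta,\sigma)$ with $\eta>2$, whatever loss of derivatives is allowed.
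\end{abstract}
\maketitle

\section{Introduction}

The cohomological equation of a circle rotation is solvable with a finite loss of derivatives exactly when the rotation number is Diophantine. For typical translation flows and interval exchange transformations (i.e.t.'s), it is solvable up to finitely many obstructions, by the work of Forni \cite{Fo97}, \cite{Fo21} and of Marmi, Moussa and Yoccoz \cite{MMY05}; see also \cite{MY16}, \cite{MUY}, \cite{FK}. The explicit condition of \cite{MMY05}, called Roth type, corresponds to the Diophantine exponent $0$. It also contains a spectral gap condition and a coherence condition on the Kontsevich--Zorich cocycle. Local linearization was proved for restricted Roth type in \cite{MMY12}. Conjugacies of low regularity have been studied by renormalization in \cite{Gh}, \cite{GU}, \cite{GGY}.

Forni, Marmi and Matheus \cite{FMM} introduced classes $DC(\eta,\theta,\sigma)$ with Diophantine exponent $\eta\geq0$. For maps of $d$ intervals, they extended the theorems of \cite{MMY05} and \cite{MMY12} to the range
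\begin{equation}\label{e.FMM}
\Big(4d+\frac{d(d-1)}\sigma\Big)\eta<\theta,
\end{equation}
and they asked for extensions of both to larger $\eta$, with a larger loss of derivatives. A related problem in \cite[\S1.2, Problem 6]{MMY12} asks which i.e.t.'s have conjugacy classes of finite codimension.

We show that the answer to the question of \cite{FMM} is positive if the regularity of the cocycle is measured in the Hodge norm, and negative for the classes $DC(\eta,\theta,\sigma)$ themselves. In \S\S\ref{ss.hodge} we attach two numbers to a suspension $M$ of an i.e.t. The first, $\kappa(M)$, is the growth rate of the Poincar\'e constant along the Teichm\"uller geodesic. It is less than $1$ whenever $\eta$ is finite. The second, $\varrho(M)$, is the classical irregularity coefficient of the cocycle. It vanishes for Lyapunov regular geodesics. Put $\nu=\kappa+\varrho$.

\begin{thma}[see Theorem \ref{t.A}]
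If $\nu<1$, then the cohomological equation is solvable, up to finitely many obstructions, with any loss of Sobolev derivatives greater than $\tau=(1+\nu)/(1-\nu)$.
\end{thma}

The hypothesis holds throughout the range \eqref{e.FMM}. It holds in fact for $\eta<\min(\sigma/4,1/8)$, whatever $d$ and $\theta$ are, and for every finite $\eta$ in the Lyapunov regular case. In particular it holds in \emph{every} Diophantine direction on the Eierlegende Wollmilchsau and the Ornithorynque, where the loss we obtain is optimal.

\begin{thmb}[see Theorem \ref{t.B}]
Let $T_0$ be an i.e.t. with $\nu<1$, let $r>\tau+2$ be an integer and let $\ell>r+\tau+2$. Near $T_0$, the $C^\ell$ simple deformations which are conjugate to $T_0$ by a diffeomorphism $C^r$-close to the identity form a $C^1$-submanifold of finite codimension.
\end{thmb}

Theorem \ref{t.B} applies to any i.e.t. whose cohomological equation is solvable with finite loss. For restricted Roth type it also gives $C^r$ conjugacies for $C^{r+1+\varepsilon}$ deformations, after a finite-dimensional correction. A result with this loss was suggested in \cite[\S1.2, Problem 6]{MMY12}.

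\begin{thmc}[see Theorem \ref{t.C}]
There is an i.e.t. of bounded type, with $\nu=1$, for which the functions with bounded Birkhoff sums have infinite codimension among the smooth functions vanishing near the singularities. For every $\eta>2$, there is an i.e.t. with infinite codimension in the same sense which lies in $DC(\eta,\theta,\sigma)$ for all $\theta,\sigma<1$.
\end{thmc}

Thus $\nu<1$ cannot be relaxed to $\nu\leq1$, and coherence cannot be dropped from the theorem of \cite{MMY05}. In higher genus, no bound on the size of the continued fraction matrices suffices by itself.

\smallskip
As in \cite{MMY05}, the proof of Theorem A passes from the derivatives of a function to the function itself. We replace special Birkhoff sums by Hodge decompositions along the Teichm\"uller geodesic, a tool brought to the subject by Forni \cite{Fo02}. Each integration then gains a factor $e^{-(1-\nu)t}$.

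The proof of Theorem B keeps the outline of Herman's Schwarzian derivative trick \cite{He}, \cite{MMY12}. In place of the Schwarzian derivative, which gains two derivatives, we use an operator which gains almost $r-1$. It is an elementary form of the para-differential change of unknown of Alinhac \cite{Al} and of Alazard and Shao \cite{AS}. Forni \cite{Fo25} applied the method of \cite{AS} to invariant surfaces, and predicted that it would give linearization beyond Roth type.

For Theorem C we compute the special Birkhoff sums of piecewise polynomials on a six-fold cover of a torus. They are governed by a twisted cocycle, like the one in \cite{BS}. We choose a direction along which the non-tautological part of the Kontsevich--Zorich cocycle makes long excursions and returns to the identity. Each excursion adds to every coefficient of the polynomial a definite contribution from the next higher one.

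\smallskip
Section \ref{s.prelim} contains the definitions and section \ref{s.statements} the precise statements. Sections \ref{s.A}, \ref{s.B} and \ref{s.C} contain the three proofs.

\section{Preliminaries}\label{s.prelim}

\subsection{Interval exchange maps}
We refer to \cite{Yo} for this subsection. Let $T$ be an i.e.t. of $I=(0,|I|)$, translating $d$ intervals $I^t_\alpha$ onto intervals $I^b_\alpha$. All our i.e.t.'s have no connections, so they are minimal. We write $\delta\psi=\psi\circ T-\psi$.

The Rauzy--Veech algorithm gives first return maps $T(n)$ to intervals $I(n)=(0,|I(n)|)$, with $|I(n+1)|\geq|I(n)|/2$. Let $\lambda_\alpha(n)$ be the lengths of the intervals exchanged by $T(n)$. Let $\Gamma(T(n))\simeq\R^d$ be the space of functions constant on each of them, with the sup norm. Summation along return orbits gives the matrices $B(m,n):\Gamma(T(m))\to\Gamma(T(n))$.

Let $n_0=0$, and let $n_{k+1}$ be the first time at which $B(n_k,n_{k+1})$ has positive entries. Then $Q_k=\|B(0,n_k)\|$ is the height of the tallest tower of level $n_k$. Each tower of level $n_{k+1}$ runs through all towers of level $n_k$, and
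\begin{equation}\label{e.lengths}
|I|/Q_{k+1}\leq|I(n_{k+1})|\leq\min_\alpha\lambda_\alpha(n_k)\leq|I|/Q_k .
\end{equation}

A \emph{suspension} of $T$ is a zippered rectangles surface $M$, with flat coordinates $(x,y)$ and marked points $\Sigma$, whose vertical flow has $T$ as first return map to $I$. Closing up the towers along $I(n)$ gives a basis $(\gamma_\alpha(n))$ of $H_1(M\setminus\Sigma,\mathbb Z)$. Evaluation on this basis identifies $\Gamma(T(n))$ with $H^1(M\setminus\Sigma,\R)\simeq H_1(M,\Sigma,\R)$, and $B(m,n)$ becomes a change of coordinates. The symplectic subspace $H^1(M,\R)$ corresponds to the image of the intersection matrix of the $\gamma_\alpha(n)$. The integral of $\chi\in\Gamma(T)$ is, up to sign, the horizontal holonomy of the corresponding relative cycle.

\subsection{Diophantine interval exchange maps}
Let $\Gamma_0\subset\Gamma(T)$ be the hyperplane of functions with zero mean. Let $\Gamma_s$ be the space of $\chi\in\Gamma(T)$ with $\|B(0,n_k)\chi\|=O(Q_k^{-\sigma})$. It is an isotropic subspace of $H^1(M,\R)$. Let $B_s$ and $B_\flat$ be the cocycles induced on the images of $\Gamma_s$ and on the quotients by these images. The class $DC(\eta,\theta,\sigma)$ of \cite{FMM} is defined by the following conditions, where $\varepsilon>0$ is arbitrary:
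\begin{itemize}
\item[(a)] $\|B(n_k,n_{k+1})\|=O(Q_k^{\eta+\varepsilon})$;
\item[(b)] $\|B(0,n_k)|_{\Gamma_0}\|=O(Q_k^{1-\theta})$;
\item[(c)] $\|B_s(n_k,n_l)\|+\|B_\flat(n_k,n_l)^{-1}\|=O(Q_l^\varepsilon)$ for $k\leq l$;\footnote{The inverse is omitted in the statement of (c) in \cite{FMM}, but it is the inverse that is used there, as in \cite{MMY05}.}
\item[(d)] $B(0,n)\chi$ does not tend to $0$ if $\chi\notin\Gamma_s$.
\end{itemize}
We say that $T$ has \emph{bounded type} if the matrices $B(n_k,n_{k+1})$ are bounded.

\subsection{Hodge norm}\label{ss.hodge}
Let $M_t$ be $M$ with the metric $e^{2t}dx^2+e^{-2t}dy^2$. For functions on $M$, the symbol $\|\cdot\|$ denotes the $L^2$ norm for $dx\,dy$. The $L^2$ norm of a $1$-form on $M_t$ is
$$\|w\,dx+f\,dy\|_t^2=e^{-2t}\|w\|^2+e^{2t}\|f\|^2 .$$
Let $\mathcal H$ be the completion of $C^\infty_c(M\setminus\Sigma)$ for the norm $\|u\|+\|du\|_0$. Points have zero capacity, so $\mathcal H$ is the usual first Sobolev space of each Riemann surface $M_t$. Every $L^2$ form has an orthogonal decomposition $du+h+*_tdv$, where $u,v\in\mathcal H$ have zero mean and $h$ is harmonic on $M_t$. The \emph{Hodge norm} $\|\xi\|_t$ of $\xi\in H^1(M,\R)$ is the least norm of a closed $L^2$ form in the class $\xi$. It is attained by the harmonic form, and $|\xi\wedge\xi'|\leq\|\xi\|_t\|\xi'\|_t$.

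Let $P_t$ be the best constant such that $\|u\|\leq P_t\|du\|_t$ for all $u\in\mathcal H$ with zero mean. Let $\Lambda(\xi)=\limsup_{t\to+\infty}\frac1t\log\|\xi\|_t$, so that $\Lambda\leq1$. We define
$$\kappa(M)=\inf\{\kappa\geq0:P_t=O(e^{\kappa t})\},\qquad
\varrho(M)=\min_{(e_i)}\max_i\big(\Lambda(e_i)+\Lambda(e_i^*)\big),$$
and $\nu(M)=\kappa(M)+\varrho(M)$. The minimum is over the bases $(e_i)$ of $H^1(M,\R)$, and $(e_i^*)$ is the dual basis for the intersection form. The number $\varrho\geq0$ is a standard coefficient of Lyapunov theory, and it vanishes exactly when the cocycle is forward regular \cite{BP}.

We have $\Lambda([dx])=-1$ and $\Lambda([dy])=1$. Let $H^{(0)}$ be the symplectic orthogonal of these two classes. Then $\varrho=0$ in genus one, and otherwise
\begin{equation}\label{e.H0}
\varrho(M)\leq2\max\{\Lambda(\xi):\xi\in H^{(0)}\setminus\{0\}\}.
\end{equation}

\subsection{Functional spaces}
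Let $J$ be the disjoint union of the closed intervals $\overline{I^t_\alpha}$. Then $H^s(J)$ and $C^k(J)$ are the piecewise Sobolev and H\"older spaces, with real exponents. We write $C_c^\infty$ for the smooth functions on $J$ which vanish near the $2d$ endpoints. Let $O_\epsilon\subset J$ be the closed $\epsilon$-neighborhood of the endpoints, and let $X^k_\epsilon$ be the space of functions in $C^k(J)$ vanishing on $O_\epsilon$. A $C^\ell$ \emph{simple deformation} of $T_0$ is a map $T_0+\phi$ with $\phi\in X^\ell_\epsilon$ for some $\epsilon>0$ and $1+D\phi>0$. Conjugacies are required to preserve each $I^t_\alpha$.

\section{Statement of the main results}\label{s.statements}

\subsection{Cohomological equation}

\begin{theorem}\label{t.A}
Let $T$ be an i.e.t. with a suspension $M$ such that $\nu=\nu(M)<1$. Let $r\geq0$ be an integer and let $s>(1+\nu)/(1-\nu)$. Then there are a finite-dimensional space $\mathcal P$ of piecewise polynomials and bounded operators $L_0:H^{r+s}(J)\to H^r(I)$ and $L_1:H^{r+s}(J)\to\mathcal P$ such that
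$$\varphi=L_1\varphi+(L_0\varphi)\circ T-L_0\varphi .$$
\end{theorem}

\begin{proposition}\label{p.DC}
Let $T$ satisfy \emph{(a)} with exponent $\eta$, and let $M$ be any suspension.
\begin{enumerate}
\item We have $\kappa(M)\leq\dfrac{(1+\eta)^3-1}{(1+\eta)^3+1}<1$.
\item If \emph{(c)} holds and $\eta<\min(\sigma/4,1/8)$, then $\nu(M)<1$.
\item If $\eta=0$ and \emph{(b)} holds with $\theta>1/2$, then $\nu(M)<1$.
\end{enumerate}
\end{proposition}

\begin{remark}
In genus at least two we have $d\geq4$. We also have $\theta\leq1$, since $\Gamma_0\cap H^1(M,\R)$ is not isotropic. So the range \eqref{e.FMM} is contained in the range of (2). In genus one, (1) already gives $\nu<1$. Within the range \eqref{e.FMM}, however, our loss can be larger than that of \cite{FMM}, and we do not count the obstructions.
\end{remark}

\begin{example}
Let $M$ be the Eierlegende Wollmilchsau or the Ornithorynque, rotated so that the vertical direction has slope $\alpha$ with respect to the squares. Assume that $|q\alpha-p|\geq c_\varepsilon q^{-1-\eta-\varepsilon}$ for all rationals $p/q$ and all $\varepsilon>0$. The Hodge norm on $H^{(0)}$ does not depend on $t$ (see \cite{FMZ}), so $\varrho=0$.

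The surface $M_t$ is tiled by a fixed number of congruent parallelograms, spanned by a reduced basis of the lattice. Their diameter is $O(e^{\kappa t})$ for every $\kappa>\eta/(2+\eta)$. Chaining the Poincar\'e inequalities of pairs of adjacent tiles gives the same bound for $P_t$. Hence Theorem \ref{t.A} holds for all $s>1+\eta$.

If $\eta$ is the exact exponent of $\alpha$, the conclusion fails for $s<1+\eta$. Indeed, suitable characters of the torus restrict on $I$ to functions $\psi=e^{iNx}$ with $N\to\infty$ and $\|\delta\psi\|_{H^{r+s}}=o(\|\psi\|_{H^r})$, while the kernel of $\delta$ has finite dimension.
\end{example}

\subsection{Linearization of interval exchange maps}
Fix an i.e.t. $T_0$ and an integer $r$. Let $S$ be the set of endpoints of all the intervals $I^t_\alpha$ and $I^b_\alpha$. Put
$$Y=\{\delta\psi:\psi\in C^r(\overline I),\ \psi|_S=0\},$$
and let $W$ be a complement of $Y\cap C_c^\infty$ in $C_c^\infty$.

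\begin{theorem}\label{t.B}
Assume that $\delta C^r(\overline I)$ contains a subspace of finite codimension of $C^k(J)$, for some real $k$ with $r+1<k<2r-1$. Then $d^*=\dim W$ is finite, and the following holds for all small $\epsilon>0$.
\begin{enumerate}
\item Let $\ell>k+1$. Near $0$, the $\phi\in X^\ell_{2\epsilon}$ such that $(T_0+\phi)\circ h=h\circ T_0$ for some $h$ which is $C^r$-close to the identity form a $C^1$-submanifold of codimension $d^*$. It is tangent to $Y\cap X^\ell_{2\epsilon}$, and $h$ is a $C^1$ function on it.
\item Let $\ell>k$. For every small $\phi\in X^\ell_{2\epsilon}$ there is a small $\chi\in W$ such that $T_0+\phi-\chi$ is conjugate to $T_0$ by a diffeomorphism $C^r$-close to the identity.
\end{enumerate}
\end{theorem}

\begin{remark}
Since $H^{r+1}\subset C^r$, Theorem \ref{t.A} gives finite codimension for all $k>r+1+\tau$, and Theorem B follows. For restricted Roth type, \cite{MY16} gives continuous solutions on a subspace of finite codimension of $C^{1+\varepsilon}(J)$. By integration, finite codimension then holds for all $k>r+1$. So (2) applies with $\ell=r+1+\varepsilon$, for every $r\geq3$.
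\end{remark}

\subsection{Maps with infinitely many obstructions}

\begin{theorem}\label{t.C}
Let $\eta>2$. There are i.e.t.'s $T_1$ and $T_2$ of genus $3$, on $7$ and $8$ intervals, with the following properties.
\begin{enumerate}
\item For each of them, $C_c^\infty$ contains an infinite-dimensional subspace whose nonzero elements all have unbounded Birkhoff sums.
\item The map $T_1$ has bounded type and satisfies \emph{(b)} with $\theta=1/2$. It has a suspension with $\kappa=0$ and $\varrho=1$.
\item The map $T_2$ belongs to $DC(\eta,\theta,\sigma)$ for all $\theta,\sigma\in(0,1)$.
\end{enumerate}
\end{theorem}

For these maps the conclusion of Theorem \ref{t.A} fails for all $r$ and $s$, and $d^*$ is infinite for all $r$. In particular, the constant $1/2$ in Proposition \ref{p.DC} is sharp.

\begin{remark}
We do not claim that $\nu<1$ is necessary for a given map. We also leave undecided the classes $DC(\eta,\theta,\sigma)$ with $\min(\sigma/4,1/8)\leq\eta\leq2$, and the structure of the $C^r$ conjugacy class when $r\leq\tau+2$.
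\end{remark}

\section{Proof of Theorem \ref{t.A}}\label{s.A}

Until \S\S\ref{ss.DCproof}, the letters $\kappa$ and $\varrho$ denote numbers slightly larger than $\kappa(M)$ and $\varrho(M)$. We choose them so that $\nu=\kappa+\varrho$ still satisfies $s(1-\nu)>1+\nu$.

\subsection{Shadowing in cohomology}

\begin{lemma}\label{l.shadow}
Let $\gamma\in\R$. To each sequence $\xi_n\in H^1(M,\R)$ with $\|\xi_{n+1}-\xi_n\|_n=O(e^{\gamma n})$ one can associate linearly a class $\xi_\infty$ such that $\|\xi_n-\xi_\infty\|_n=O(e^{(\gamma+\varrho)n})$.
\end{lemma}

\begin{proof}
Take a basis $(e_i)$ realizing $\varrho(M)$, and put $\gamma_i=\gamma+\Lambda(e_i^*)$. The coordinates $\xi^i_n=\xi_n\wedge e_i^*$ have increments $O(e^{(\gamma_i+\varepsilon)n})$ for every $\varepsilon>0$. Let $\xi^i_\infty=\lim\xi_n^i$ if $\gamma_i<0$, and $\xi^i_\infty=0$ otherwise. In both cases $\xi^i_n-\xi^i_\infty=O(e^{(\gamma_i+\varepsilon)n})$. Now multiply by $\|e_i\|_n=O(e^{(\Lambda(e_i)+\varepsilon)n})$.
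\end{proof}

\subsection{Approximate solutions}
We say that $f\in L^2(M)$ has \emph{order} $\gamma$ if there are $u_n\in\mathcal H$ such that
\begin{equation}\label{e.order}
\|f-\partial_yu_n\|=O(e^{(\gamma-1)n}),\qquad\|u_{n+1}-u_n\|=O(e^{(\gamma+\kappa)n}).
\end{equation}
Derivatives are taken in the weak sense on $M\setminus\Sigma$. If $\gamma<-\kappa$, then $u_n$ converges in $L^2$ to a solution of $\partial_yu=f$.

\begin{lemma}\label{l.step}
Let $f,f_n,w_n\in L^2(M)$ satisfy
\begin{gather*}
\|f-f_n\|=O(e^{(\gamma-1)n}),\qquad\|w_{n+1}-w_n\|=O(e^{(\gamma+1)n}),\\
\|\partial_xf_n-\partial_yw_n\|=O(e^{(\gamma-\kappa)n}).
\end{gather*}
There is a class $\xi_\infty\in H^1(M,\R)$, linear in these data, such that $f$ has order $\gamma+\varrho$ if $\xi_\infty=0$. The functions $u_n$ are also linear in the data.
\end{lemma}

\begin{proof}
Decompose $\beta_n=w_n\,dx+f_n\,dy$ on $M_n$ as $du_n+h_n+*_ndv_n$. Since $C^\infty_c(M\setminus\Sigma)$ is dense in $\mathcal H$, we may integrate by parts:
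$$\|dv_n\|_n^2=\Big|\int\beta_n\wedge dv_n\Big|=\Big|\int(\partial_xf_n-\partial_yw_n)v_n\Big|
\leq\|\partial_xf_n-\partial_yw_n\|\,P_n\|dv_n\|_n .$$
Thus $\|*_ndv_n\|_n=O(e^{\gamma n})$. The first two hypotheses give $\|\beta_{n+1}-\beta_n\|_n=O(e^{\gamma n})$. The norms $\|\cdot\|_n$ and $\|\cdot\|_{n+1}$ differ by a factor at most $e$, so
\begin{equation}\label{e.incr}
\|d(u_{n+1}-u_n)+h_{n+1}-h_n\|_n=O(e^{\gamma n}).
\end{equation}
This form is closed and represents $[h_{n+1}]-[h_n]$. Lemma \ref{l.shadow} therefore applies to $\xi_n=[h_n]$.

Suppose that $\xi_\infty=0$. Then $\|h_n\|_n=O(e^{(\gamma+\varrho)n})$. The function $f_n-\partial_yu_n$ is the coefficient of $dy$ in $h_n+*_ndv_n$, so its norm is $O(e^{(\gamma+\varrho-1)n})$. By \eqref{e.incr} and the Poincar\'e inequality, $\|u_{n+1}-u_n\|=O(e^{(\gamma+\varrho+\kappa)n})$.
\end{proof}

Suppose that $\partial_xf$ has order $\gamma$, with approximate solutions $w_n$. Then Lemma \ref{l.step} applies with $f_n=f$ and with $\gamma-1+\kappa$ in place of $\gamma$. So, under finitely many linear conditions,
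\begin{equation}\label{e.gain}
\partial_xf\text{ has order }\gamma\quad\Longrightarrow\quad f\text{ has order }\gamma-(1-\nu).
\end{equation}

\subsection{End of proof of Theorem \ref{t.A}}
First let $r=0$. Decreasing $s$ slightly, write $s=p+\beta$ with $p$ an integer, $0<\beta<1$ and $\beta\neq1/2$. On a subspace of finite codimension of $H^s(J)$, the extension of $\varphi$ by zero belongs to $H^s(\R)$. We consider only such $\varphi$.

Fix an embedded strip $I\times(0,y_0)\subset M$ and a function $\omega\in C_c^\infty(0,y_0)$ of integral $1$. For $0\leq j\leq p$, let $f^{(j)}=D^j\varphi(x)\,\omega(y)$ on the strip and $f^{(j)}=0$ elsewhere. Then $\partial_xf^{(j)}=f^{(j+1)}$ for $j<p$.

The function $D^p\varphi$ lies in the interpolation space $[L^2(I),H^1_0(I)]_\beta$. Let $\varphi_n$ be its sine series truncated at frequency $e^{(1-\kappa)n}$. Then
$$\|D^p\varphi-\varphi_n\|_{L^2}=O(e^{-\beta(1-\kappa)n}),\qquad\|D\varphi_n\|_{L^2}=O(e^{(1-\beta)(1-\kappa)n}).$$
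Apply Lemma \ref{l.step} to $f^{(p)}$, with $f_n=\varphi_n(x)\omega(y)$, $w_n=0$ and $\gamma=1-\beta(1-\kappa)$. Then apply \eqref{e.gain} $p$ times. For $\varphi$ in a subspace of finite codimension, $f^{(0)}$ has order
$$1+\varrho-\beta(1-\kappa)-p(1-\nu)\leq1+\varrho-s(1-\nu)<-\kappa .$$
Hence $f^{(0)}=\partial_yu$ with $u\in L^2(M)$. The function $u$ is absolutely continuous on almost every vertical line. Its trace $\psi$ on $I$ belongs to $L^2(I)$, and $\delta\psi=\varphi$.

If $D\varphi=\delta\psi$ and $\Psi$ is a primitive of $\psi$, then $\varphi-\delta\Psi$ is piecewise constant. By induction on $r$, the space $\delta H^r(I)\cap H^{r+s}(J)$ has finite codimension in $H^{r+s}(J)$. It is the image under a bounded operator of the Hilbert space $\{\psi\in H^r(I):\delta\psi\in H^{r+s}(J)\}$, so it is closed. Piecewise polynomials are dense, so they contain a complement $\mathcal P$. The open mapping theorem gives $L_0$ and $L_1$. \qed

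\subsection{Proof of Proposition \ref{p.DC}}\label{ss.DCproof}
Increasing $\eta$ by an arbitrarily small amount, we may assume that $Q_{k+1}=O(Q_k^{1+\eta})$.

Let $u\in C^\infty_c(M\setminus\Sigma)$ and let $\ell>0$ be small. By averaging, the strip $I\times(0,y_0)$ contains a horizontal segment $K$ of length $\ell$ with $\int_K|\partial_xu|^2\leq C\ell\|\partial_xu\|^2$. The oscillation of $u$ on $K$ is then at most $C\ell\|\partial_xu\|$. Take the least $k$ with $2|I|/Q_{k-1}\leq\ell$. By \eqref{e.lengths}, $K$ crosses a tower of level $n_k$. So $K$ meets every vertical segment of length $CQ_{k+1}=O(\ell^{-(1+\eta)^3})$. Integrating along the vertical flow, which preserves area, we get
$$\inf_{a\in\R}\|u-a\|\leq C\ell\|\partial_xu\|+C\ell^{-(1+\eta)^3}\|\partial_yu\| .$$
Hence $P_t\leq C(\ell e^t+\ell^{-(1+\eta)^3}e^{-t})$. Optimizing $\ell$ gives (1). The bound in (1) equals $\tanh(\frac32\log(1+\eta))$, so $\kappa(M)\leq3\eta/2$.

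Next we compare norms. Put $Q=Q_k$, and suppose that $Q_{k-1}\leq e^t\leq Q$. By \eqref{e.lengths},
$$\lambda_\alpha:=\lambda_\alpha(n_k)\geq cQ^{-1-\eta},\qquad|I(n_k)|\leq CQ^{-1+\eta},$$
and $I(n_k)$ lies in the base of a single tower of level $n_{k-1}$. So there is an embedded rectangle above $I(n_k)$ of height $h=cQ^{1-2\eta}$.

Replace the part of the tower over $I^t_\alpha(n_k)$ below height $h$ by the parallelogram from $I^b_\alpha(n_k)\times\{0\}$ to $I^t_\alpha(n_k)\times\{h\}$. This gives a closed band along $\gamma_\alpha(n_k)$. The differential of its transverse coordinate, normalized to vary from $0$ to $1$, is a closed $L^2$ form dual to $\gamma_\alpha(n_k)$. The square of its norm at time $t$ is at most
$$Ce^{-2t}\frac Q{\lambda_\alpha}+e^{2t}\frac{|I(n_k)|^2}{h\lambda_\alpha}\leq C(Q^{3\eta}+Q^{5\eta}).$$
Every $\chi\in H^1(M,\R)$ is a combination of these classes with coefficients $O(\|B(0,n_k)\chi\|)$. Therefore
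\begin{equation}\label{e.compare}
\|\chi\|_t\leq CQ_k^{5\eta/2}\|B(0,n_k)\chi\|\qquad\text{for }Q_{k-1}\leq e^t\leq Q_k .
\end{equation}
Since $H^{(0)}\subset\Gamma_0$, assertion (3) follows from \eqref{e.compare} and \eqref{e.H0}.

For (2), let $\Gamma_s^\perp$ be the symplectic orthogonal of $\Gamma_s$. The cocycle on $\Gamma_s^\perp$ is the transpose of the inverse of the cocycle on $H^1(M,\R)/\Gamma_s$. By (c), its norm is $O(Q_k^\varepsilon)$. So \eqref{e.compare} gives $\Lambda\leq-\sigma+5\eta/2$ on $\Gamma_s$, and $\Lambda\leq\frac52\eta(1+\eta)\leq3\eta$ on $\Gamma_s^\perp$. Complete a basis of $\Gamma_s$ to a symplectic basis. In each dual pair, either one vector lies in $\Gamma_s$ or both lie in $\Gamma_s^\perp$. Hence
$$\nu(M)\leq\tfrac32\eta+\max\big(1-\sigma+\tfrac52\eta,\ 6\eta\big)<1 .\qed$$

\section{Proof of Theorem \ref{t.B}}\label{s.B}

\subsection{The linear problem}
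The space $Y\cap C^k(J)$ has finite codimension in $C^k(J)$. It is the image of a Banach space under a bounded operator, so it is closed. In particular $\dim W<\infty$, and $Y+W$ contains the $C^k$-closure of $C_c^\infty$. After a slight increase of $k$, which preserves the strict inequalities of the statement, $Y+W$ therefore contains every space $X^k_\epsilon$.

Take $\epsilon$ so small that $W\subset X^k_{2\epsilon}$ and that the points of $S$ are more than $6\epsilon$ apart. Put
$$U=\{u\in C^r(\overline I):u|_S=0,\ \delta u=0\text{ on }O_\epsilon\}.$$
Each $\varphi\in X^k_\epsilon$ can be written as $\delta v+\chi$ with $(v,\chi)\in U\times W$, in only one way by minimality. The operator $L:\varphi\mapsto(v,\chi)$ is bounded, by the closed graph theorem.

Let $\phi\in X^\ell_{2\epsilon}$. A map $h=\mathrm{id}+u$ close to the identity conjugates $T_0$ to $T_0+\phi$ if and only if $u\in U$ and
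\begin{equation}\label{e.conj}
u\circ T_0=F(\phi,u):=u+\phi\circ(\mathrm{id}+u).
\end{equation}

\subsection{A substitute for the Schwarzian derivative}
Let $\E^a$ be the space of sequences $(f_j)_{j\geq0}$ in $C^\infty(J)$ for which all the norms $\sup_j2^{j(a-m)}\|f_j\|_{C^m}$, $m=0,1,\dots$, are finite. A map into $\E^a$ is called $C^1$ if it is $C^1$ for each of these norms. Only finitely many of them will matter. The following operations are bounded:
\begin{itemize}
\item the product $\E^a\times\E^{a'}\to\E^{a+a'}$;
\item the derivative $D:\E^a\to\E^{a-1}$;
\item the sum $\sum_j:\E^a\to C^{a'}(J)$, for $0\leq a'<a$.
\end{itemize}
Moreover $f\mapsto1/f$ is smooth on $\{f\in\E^0:\inf|f_j|>0\}$. We write $\Delta f_j=f_{j+1}-f_j$.

Fix $b\in(r-1,r)$ with $2b-1>k$. Call $(u_j)$ \emph{admissible} if $u_0=0$, $(\Delta u_j)\in\E^b$ and $\sup|Du_j|<1$. Then $(u_j)$ and $(Du_j)$ belong to $\E^0$. We set
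$$\V[u_j]=\sum_{j\geq0}a_j\,\Delta u_j,\qquad a_j=\frac1{1+Du_j}.$$

\begin{lemma}\label{l.path}
Let $(u_j)$ and $(\tilde u_j)$ be admissible with the same limit. Then $\V[\tilde u_j]-\V[u_j]$ is the sum of a sequence in $\E^{2b-1}$ which depends smoothly on $(\Delta u_j)$ and $(\Delta\tilde u_j)$.
\end{lemma}

\begin{proof}
Let $w_j=\tilde u_j-u_j$. Estimate $\|w_j\|_{C^m}$ from $w_j=\sum_{i<j}\Delta w_i$ when $m>b$, and from $w_j=-\sum_{i\geq j}\Delta w_i$ when $m<b$. This shows that $(w_j)\in\E^b$. Direct computation gives
$$\tilde a_j\Delta\tilde u_j-a_j\Delta u_j=\Delta(aw)_j+a_ja_{j+1}\,w_{j+1}\,D\Delta u_j-a_j\tilde a_j\,\Delta\tilde u_j\,Dw_j .$$
The first term on the right sums to $0$, and the other two lie in $\E^{2b-1}$.
\end{proof}

We now attach a standard sequence to each $u\in C^r(J)$. Call \emph{cut points} the points of $S$ and the points at distance $\epsilon$ from $S$. Multiply the Taylor polynomial of order $r$ of $u$ at each cut point by a fixed bump function, centered there, of radius $\epsilon/2$ and equal to $1$ near its center. Let $Hu$ be the sum of these products.

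Fix a smooth function $\zeta$ equal to $0$ on $[0,\epsilon/4]$ and to $1$ on $[\epsilon/2,\infty)$. Let $\zeta_j(x)$ be its value at $2^j$ times the distance from $x$ to the cut points. Fix a smooth kernel $K$ of integral $1$, supported in $(-\epsilon/4,\epsilon/4)$, whose moments of orders $1,\dots,\lceil\ell\rceil+1$ vanish. Put $K_j(x)=2^jK(2^jx)$ and
$$u_0=0,\qquad u_j=Hu+K_j*\big(\zeta_j(u-Hu)\big)\quad(j\geq1).$$
The $r$-jets of $u-Hu$ vanish at the cut points. The usual estimates for convolutions therefore give
$$\|u-u_j\|_{C^m}\leq C2^{j(m-r)}\|u\|_{C^r}\ \ (m\leq r),\qquad
\|u_j\|_{C^m}\leq C_m2^{j(m-r)}\|u\|_{C^r}\ \ (m\geq r).$$
So $u\mapsto(\Delta u_j)$ is a bounded linear map into $\E^r$. If $u\in C^r(\overline I)$, the $u_j$ are smooth on $\overline I$.

For small $u$, define $\V(u)=\V[u_j]$ with this sequence. Summation by parts gives
$$\V(u)=u-\sum_ja_ja_{j+1}\,D\Delta u_j\,(u-u_{j+1}).$$
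The $j$-th term has $C^r$ norm $O(2^{-j(r-1)}\|u\|^2_{C^r})$. Hence $\V$ is a smooth map near $0$ in $C^r(J)$, and $D\V(0)=\Id$.

Between two consecutive cut points, $\V(u)$ depends only on the restriction of $u$ to that interval, by a rule which commutes with translations. Also $\V(u)=u$ at the cut points. It follows that $\V$ restricts to a local diffeomorphism of $U$.

\subsection{The conjugacy equation}
Define
$$\N(\phi,u)=\delta\V(u)-\V(u\circ T_0)+\V(F(\phi,u)).$$
Since $\V$ is injective near $0$, equation \eqref{e.conj} is equivalent to $\delta\V(u)=\N(\phi,u)$.

\begin{lemma}\label{l.N}
If $\ell>k+1$, then $\N$ is a $C^1$ map from a neighborhood of $0$ in $X^\ell_{2\epsilon}\times U$ to $X^k_\epsilon$, and $D\N(0,0)(\phi,u)=\phi$. If $\ell>k$, then $\N$ is continuous on such a neighborhood, has relatively compact image in $X^k_\epsilon$, and is Lipschitz in $\phi$ uniformly in $u$.
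\end{lemma}

\begin{proof}
On $O_\epsilon$ we have $u\circ T_0=u=F(\phi,u)$, so $\N$ vanishes there. Since $\ell>r+1$, the maps $F$ and $\N$ are $C^1$ with values in $C^r(J)$. The formula for $D\N(0,0)$ follows from $D\V(0)=\Id$. It remains to prove the gain of regularity.

Let $\phi_0=0$ and $\phi_j=K_j*\phi$ for $j\geq1$. Then $(\Delta\phi_j)\in\E^\ell$. Since $\ell>4$, we also have $(D^i\phi_j)\in\E^0$ for $i\leq4$. Put $h_j=\mathrm{id}+u_j$ and $z_j=u_j+\phi_j\circ h_j$. Then $z_j\to F=F(\phi,u)$, and
$$1+Dz_j=(1+D\phi_j\circ h_j)(1+Du_j),\qquad\Delta z_j=(1+D\phi_j\circ h_j)\Delta u_j+R_j,$$
where
$$R_j=(\Delta\phi_j)\circ h_{j+1}+(\Delta u_j)^2\int_0^1(1-t)\,D^2\phi_j(h_j+t\Delta u_j)\,dt .$$
Hence $\V[z_j]-\V[u_j]=\sum_jR_j/(1+Dz_j)$. Writing $(u\circ T_0)_j$ and $F_j$ for the standard sequences of $u\circ T_0$ and $F$, we get
\begin{equation}\label{e.N}
\N=\Big(\V[u_j\circ T_0]-\V[(u\circ T_0)_j]\Big)+\Big(\V[F_j]-\V[z_j]\Big)+\sum_j\frac{R_j}{1+Dz_j}.
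\end{equation}

Since $(Dh_j)\in\E^0$, the chain rule shows that $(G_j)\mapsto(G_j\circ h_j)$ is bounded on every $\E^a$. Consider the identity
$$G_j\circ\tilde h_j-G_j\circ h_j=(\tilde h_j-h_j)\int_0^1DG_j\big(h_j+t(\tilde h_j-h_j)\big)\,dt .$$
It shows that composition is Lipschitz in $(h_j)$ with values in $\E^{a-1}$. By interpolation of the weights, it is continuous with values in $\E^{a-\varepsilon}$. Applying this to $DG$, we see that composition is $C^1$ in $(G,h)$ with values in $\E^{a-1-\varepsilon}$. The same identity shows that it is $C^1$ with values in $\E^0$ when $G$, $DG$ and $D^2G$ lie in $\E^0$.

Suppose that $\ell>k+1$. Then $(R_j)$ is a $C^1$ function of $(\phi,u)$ with values in $\E^a$ for some $a>k$, and $(\Delta z_j)$ is $C^1$ with values in $\E^r$. By Lemma \ref{l.path}, all three terms of \eqref{e.N} are $C^1$ with values in $C^k(J)$.

Suppose only that $\ell>k$. Then the same sequences are bounded in these spaces, and they are affine in $\phi$ for fixed $u$. So $\N$ is bounded, and Lipschitz in $\phi$, with values in $C^{k'}(J)$ for some $k'>k$. Compactness in $C^k(J)$ follows. Continuity follows by interpolation with $C^r(J)$.
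\end{proof}

\subsection{End of proof of Theorem \ref{t.B}}
For small $(v,\chi)\in U\times W$, put
$$\Theta_\phi(v,\chi)=L\big(\N(\phi-\chi,\V^{-1}(v))+\chi\big).$$
A pair $(v,\chi)$ is fixed by $\Theta_\phi$ exactly when $\mathrm{id}+\V^{-1}(v)$ conjugates $T_0$ to $T_0+\phi-\chi$.

Let $\ell>k+1$. By Lemma \ref{l.N}, $\Theta$ is $C^1$ and $D\Theta_0(0,0)=0$. The implicit function theorem gives a unique small fixed point $(v(\phi),\chi(\phi))$. It is $C^1$ in $\phi$, with derivative $L$ at $0$. Thus $\phi\mapsto\chi(\phi)$ is a submersion to $W$, and its derivative at $0$ has kernel $Y\cap X^\ell_{2\epsilon}$. Its zero set is the local conjugacy class. This proves (1).

Let $\ell>k$. The elements of $W$ are smooth, so we still have $\Theta_0(v,\chi)=o(\|v\|+\|\chi\|)$. By Lemma \ref{l.N}, $\Theta_\phi-\Theta_0=O(\|\phi\|_{C^\ell})$. Hence $\Theta_\phi$ maps any given small ball into itself once $\phi$ is small enough. It is continuous and compact, and Schauder's theorem proves (2). \qed

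\section{Proof of Theorem \ref{t.C}}\label{s.C}

\subsection{A skew product}
Let $\mathbb F$ be the free group on $a,b$, and let $\omega=e^{2\pi i/3}$. Define a unitary representation of $\mathbb F$ by
$$\pi(a)=\begin{pmatrix}0&\omega\\1&0\end{pmatrix},\qquad\pi(b)=\begin{pmatrix}\omega&0\\0&\omega^2\end{pmatrix}.$$
Then $\pi(a)^2=\omega\,\Id$, and $\pi(aba^{-1}b^{-1})=\mathrm{diag}(\omega,\omega^2)$. The group $\mathbb F$ acts transitively, on the right, on the set $\Omega$ of the six row vectors $(\omega^j,0)$ and $(0,\omega^j)$.

Given $\lambda_a,\lambda_b>0$, let $\xi:\mathbb F\to\R$ be the homomorphism with $\xi(a)=\lambda_b$ and $\xi(b)=-\lambda_a$. Put $I_a=[-\lambda_a,0)$ and $I_b=[0,\lambda_b)$. Consider the skew product over a rotation
$$(x,v)\mapsto(x+\xi(u),v\pi(u)),\qquad x\in I_u,\ u\in\{a,b\},\ v\in\Omega .$$
Suspend the rotation to a torus with one marked point. The skew product is then a return map of the vertical flow on a six-fold cover $M$ of this torus. The commutator acts on $\Omega$ as two $3$-cycles, so $M$ has a set $\Sigma$ of two cone points and has genus $3$.

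A word $u\in\mathbb F$ acts on $\C^2$-valued polynomials by $\mathbf u=\pi(u)e^{\xi(u)D}$. Any two polynomials $\Phi(a),\Phi(b)$ extend to a cocycle, by the rule $\Phi(uu')=\Phi(u)+\mathbf u\Phi(u')$. They also define the function
$$\varphi_\Phi(x,v)=v\,\Phi(u)(x),\qquad x\in I_u,\ u\in\{a,b\}.$$
If an orbit segment starting at $(x,v)$ has itinerary $u\in\mathbb F$, the Birkhoff sum of $\varphi_\Phi$ along it is $v\,\Phi(u)(x)$.

The Euclidean algorithm induces the rotation on smaller intervals around $0$. It changes the pair of return words by one of the moves
$$\sA:(a,b)\mapsto(a,ba)\quad\text{if }\lambda_a>\lambda_b,\qquad\sB:(a,b)\mapsto(ab,b)\quad\text{if }\lambda_a<\lambda_b .$$
We keep writing $(a,b)$ for the current pair, and we read words in the moves from left to right.

When $\pi(a)$ has no eigenvalue $1$, the operator $\ba-1$ is invertible on polynomials, and we set
$$Z=\Phi(b)-(\bb-1)(\ba-1)^{-1}\Phi(a).$$
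This polynomial vanishes for coboundaries $\Phi(u)=(\mathbf u-1)\Psi$. To compute the effect of a move on $Z$, we may therefore assume that $\Phi(a)=0$ and $\Phi(b)=Z$. Then we see that $\sA$ does not change $Z$. For $\sB^j$ with $j\in\mathbb Z$, put $a'=ab^j$. We have $\Phi(a')=\ba\frac{\bb^j-1}{\bb-1}Z$, so $Z$ is multiplied by
\begin{equation}\label{e.move}
1-(\bb-1)(\ba'-1)^{-1}\ba\frac{\bb^j-1}{\bb-1}=(\bb-1)(\ba'-1)^{-1}(\ba-1)(\bb-1)^{-1}.
\end{equation}
The left side is a power series in $D$. The equality is one of meromorphic functions of a variable $z$ substituted for $D$.

\subsection{Four blocks}
Let $m$ be a large multiple of $3$. Define
$$W_1^\pm=\sA^2\sB^{\pm m}\sA^4,\qquad W_2^\pm=\sA^4\sB^{\mp m}\sA^2,\qquad
E_1=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad E_2=\begin{pmatrix}0&0\\1&0\end{pmatrix}.$$
Each block $W_i^\pm$ preserves the pair $(\pi(a),\pi(b))$. During its moves $\sB$, the matrix $\pi(b)$ is $\mathrm{diag}(\omega^2,1)$ if $i=1$, and $\mathrm{diag}(1,\omega)$ if $i=2$. Let $q$ be the value of $\xi(b)$ during these moves. Let $p$ and $p'$ be the values of $\xi(a)$ before and after the block.

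\begin{lemma}\label{l.block}
The block $W_i^\pm$ multiplies $Z$ by $G(D)$, where $G(z)$ is a holomorphic function of $(pz,qz)$ near the origin and
$$G(z)=f(z)\big(\Id\pm m(1+c_0\vartheta z)E_i\big)+O(z^2).$$
Here $f$ is scalar, $f(0)=1$, $c_0=\sqrt{-1}/(2\sqrt3)$, and $\vartheta=p+p'-(-1)^iq$.
\end{lemma}

\begin{proof}
Let $j$ be the exponent of $\sB$. Put $X=e^{pz}$, $Y=e^{qz}$ and $X'=e^{p'z}=XY^j$. Since $\pi(a')=\pi(a)$ has square $\omega\,\Id$, formula \eqref{e.move} gives
$$G=\frac{\omega XX'-1}{\omega X'^2-1}\Big(\Id+\frac{X-X'}{\omega XX'-1}(\bb-1)\pi(a)(\bb-1)^{-1}\Big).$$
The second term in the bracket is antidiagonal. For $i=1$ its lower entry is $O(z^2)$. For $i=2$ its upper entry is $O(z^2)$. The remaining entries are, respectively,
$$\frac{X-X'}{Y-1}\cdot\frac{Y-\omega}{\omega XX'-1}\qquad\text{and}\qquad\frac{X-X'}{Y-1}\cdot\frac{\omega Y-1}{\omega XX'-1}.$$
Now use
$$\frac{X-X'}{Y-1}=-j\Big(1+\frac{p+p'-q}2z\Big)+O(z^2),\qquad\frac1{1-\omega}=\frac12+c_0,\qquad\frac\omega{\omega-1}=\frac12-c_0 .$$
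Up to $O(z^2)$, the two entries are $j(1+c_0(p+p'+q)z)$ and $-j(1+c_0(p+p'-q)z)$.
\end{proof}

The moves act on the abelianization of $\mathbb F$ by matrices, and for these matrices
$$\sA\sB^{-m}\sA=-\sB\sA^{m-2}\sB .$$
Up to sign, each block thus has the matrix of a positive word. An infinite sequence of blocks defines an infinite positive word, hence a rotation with bounded partial quotients. We take $\lambda_a,\lambda_b$ to be its lengths, with sum $1$.

At the end of each block, $(\xi(a),\xi(b))=\pm(\lambda_b',-\lambda_a')$, where $\lambda'_a,\lambda'_b$ are the lengths of the induced rotation. The sign changes exactly at the blocks $W_1^-$ and $W_2^+$. The next positive word begins with between one and four letters $\sA$, so $1\leq\lambda_a'/\lambda_b'\leq5$. Since this value of $\xi(b)$ is $q+2p'$ or $q+4p'$, we get $3|p'|\leq|q|\leq9|p'|$. With $p'=p\pm mq$, this gives
\begin{equation}\label{e.ratio}
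2m\leq|p/p'|\leq10m,\qquad\vartheta=p\,(1+O(1/m)).
\end{equation}
Also, $1/|p|$ is comparable to the norm of the matrix of all preceding blocks. Below, constants may depend on $m$, except those in $O(1/m)$.

\subsection{The excursions}
Our sequence of blocks is a concatenation of \emph{excursions}, indexed by $k\geq0$:
$$W^+_{i_1}\cdots W^+_{i_N}\,W^-_{i_N}\cdots W^-_{i_1},\qquad i_n\in\{1,2\},\quad i_n\equiv n+k\pmod2 .$$
Let $\mu=(m+\sqrt{m^2+4})/2$. We take $N=N_k$ to be the least positive multiple of $4$ such that $\mu^{2N}$ is at least the norm of the matrix of all blocks up to the middle of excursion $k$. It exists, because each block has norm at most $Cm<\mu^2$ with $C$ absolute.

Number the blocks of excursion $k$ from $1$ to $2N$, with data $p_n,\vartheta_n,G_n$, and put $t_k=-\log|p_1|$. By the choice of $N$,
\begin{equation}\label{e.peak}
|p_N|\mu^{2N}\asymp1 .
\end{equation}
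Together with \eqref{e.ratio}, this gives
\begin{equation}\label{e.times}
t_k-O(1)\leq t_{k+1}-t_k\leq\frac{2\log(10m)}{\log(m/10)}\,t_k+O(1)\leq\eta t_k+O(1),
\end{equation}
provided $m$ is large enough in terms of $\eta>2$. Each excursion contains $N$ changes of sign, so $p_1>0$.

For a row vector $r=(r',r'')$, let $r^\perp$ be the column vector with entries $r'',-r'$. The matrix $r^\perp r$ has square $0$.

\begin{lemma}\label{l.exc}
Excursion $k$ multiplies $Z$ by $\mathcal G_k(D)$, where $\mathcal G_k(0)=\Id$. Each Taylor coefficient of $\mathcal G_k$ is bounded in $k$, and
$$\mathcal G_k'(0)=c_0\beta_k\,r^\perp r+o(1).$$
Here $r=(1,\mu)$ for even $k$ and $r=(\mu,1)$ for odd $k$. The numbers $\beta_k$ are real, $|\beta_k|\asymp1$, and the sign of $\beta_k$ depends only on the parity of $k$.
\end{lemma}

\begin{proof}
Let $\rho_n=G_n(0)\cdots G_1(0)\in SL(2,\mathbb Z)$. Then $\rho_{2N-n}=\rho_n$, so $\rho_{2N}=\Id$ and
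\begin{equation}\label{e.prod}
\mathcal G_k(z)=\prod_{n=2N}^1\rho_{n-1}^{-1}\big(G_n(0)^{-1}G_n(z)\big)\rho_{n-1}.
\end{equation}
For $n\leq N$ we have $\rho_{n-1}^{-1}E_{i_n}\rho_{n-1}=-(-1)^{i_n}r_n^\perp r_n$, where $r_n$ is the row of $\rho_{n-1}$ with index $3-i_n$. These rows satisfy $r_{n+1}=mr_n+r_{n-1}$. So $r_n=c\mu^n(r+o(1))$ as $n\to\infty$, with $c>0$, and $\|\rho_n\|\asymp\mu^n$.

By \eqref{e.ratio}, the quantity $|p_n|\mu^{2n}$ is multiplied by at least $m/10$ at each step. With \eqref{e.peak} we obtain
\begin{equation}\label{e.sum}
\sum_{n=1}^{2N}|p_n|\,\|\rho_{n-1}\|^2=O(1).
\end{equation}
For large $k$ and $|z|\leq1$ we have $G_n(0)^{-1}G_n(z)=\Id+O(|p_n|)$. By \eqref{e.prod} and \eqref{e.sum}, $\mathcal G_k$ is uniformly bounded on the unit disc. Cauchy's estimates bound its Taylor coefficients.

Now differentiate \eqref{e.prod} at $0$, and group block $n$ with block $2N+1-n$. By Lemma \ref{l.block},
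$$\mathcal G_k'(0)=-c_0m\sum_{n=1}^N(-1)^{i_n}(\vartheta_n-\vartheta_{2N+1-n})\,r_n^\perp r_n+O(|p_1|).$$
By \eqref{e.ratio}, $\vartheta_n-\vartheta_{2N+1-n}=p_n(1+O(1/m))$, and the term $n=N$ dominates the sum. Since $N_k\to\infty$, the stated formula holds with
$$\beta_k=-(-1)^{i_N}c^2m\,p_N\mu^{2N}(1+O(1/m)).$$
Because $4$ divides $N$, both $i_N$ and the sign of $p_N$ depend only on the parity of $k$.
\end{proof}

\subsection{Unbounded Birkhoff sums}

\begin{proposition}\label{p.unbounded}
Suppose that $\Phi(a)=0$ and that $\Phi(b)$ has degree $e\geq1$, for the initial generators $a,b$. Then the Birkhoff sums of $\varphi_\Phi$ are unbounded.
\end{proposition}

\begin{proof}
Let $Z_k=\mathcal G_{k-1}(D)\cdots\mathcal G_0(D)\Phi(b)$, and let $\chi=D^e\Phi(b)\in\C^2\setminus\{0\}$. Expand the product in powers of $D$. Since the Taylor coefficients are bounded,
$$Z_k(0)=\sum_{k>k_1>\dots>k_e\geq0}\mathcal G'_{k_1}(0)\cdots\mathcal G'_{k_e}(0)\,\chi+O(k^{e-1}).$$
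Replace each factor by its main term from Lemma \ref{l.exc}. The error is $o(k^e)$.

Only sequences of alternating parity now contribute. They form two families, according to the parity of $k_1$, each with $\asymp k^e$ elements. Within a family, the terms are multiples of one vector by positive numbers $\asymp1$. These two vectors lie on the distinct lines $\C(1,\mu)^\perp$ and $\C(\mu,1)^\perp$. They are not both zero, since the rows $(1,\mu)$ and $(\mu,1)$ do not both annihilate $\chi$. Hence $|Z_k(0)|\asymp k^e$.

At the start of excursion $k$, our pair $(a,b)$ and the pair of true return words have the same abelianization. By Nielsen's theorem, an automorphism of $\mathbb F$ acting trivially on the abelianization is inner \cite[\S I.4]{LS}. So the two pairs are conjugate by some $g\in\mathbb F$. All moves preserve the commutator $aba^{-1}b^{-1}$. Thus $g$ centralizes it, and is a power of it. In particular $\xi(g)=0$, and the polynomial $Z$ of the true return words is $\pi(g)Z_k$.

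Suppose that the Birkhoff sums are bounded. Then the values of $\Phi$ on the two return words are polynomials of degree at most $e$, each uniformly bounded on an interval of length $\asymp e^{-t_k}$ adjacent to $0$. So their images under $(e^{-t_k}D)^j$ are bounded at $0$, for every $j$. By the definition of $Z$, the vectors $\pi(g)Z_k(0)$ are bounded. This is a contradiction, because $\pi(g)$ is unitary.
\end{proof}

We now pass to compactly supported functions. Consider the equations
$$\ba\psi_2-\psi_1=\ba\psi_3-\psi_4=\Phi(a),\qquad\bb\psi_4-\psi_1=\bb\psi_3-\psi_2=\Phi(b).$$
They reduce to $(\ba\bb-\bb\ba)\psi_3=\Phi(ab)-\Phi(ba)$. They have polynomial solutions, since $\pi(ab)-\pi(ba)$ is invertible. Take a smooth $\psi$ equal to $\psi_1,\psi_2,\psi_3,\psi_4$ near $0$, $\lambda_b$, $\lambda_b-\lambda_a$, $-\lambda_a$ respectively. Subtracting the coboundary of $v\,\psi(x)$ makes $\varphi_\Phi$ vanish near all endpoints. Multiplying by a vertical bump function, we obtain an infinite-dimensional subspace of $C_c^\infty(M\setminus\Sigma)$ whose nonzero elements $f$ have unbounded ergodic integrals.

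Let $T$ be any i.e.t. with suspension $M$, where regular points may also be marked. The sides of its rectangles form finitely many disjoint vertical segments and stars of separatrices. Integrating $f$ along them, we find $u\in C_c^\infty(M\setminus\Sigma)$ such that $f-\partial_yu$ vanishes near these sides. The integral of $f-\partial_yu$ over return orbits is then an element of $C_c^\infty$ with unbounded Birkhoff sums. Carrying this out on a basis, we see that the functions with bounded Birkhoff sums have infinite codimension in the complexification of $C^\infty_c$, hence in $C_c^\infty$. So assertion (1) holds for every such $T$.

\subsection{The map $T_1$}
Let $I$ be a horizontal segment starting at a cone point. Choose its other endpoint so that the first return map $T_1$ exchanges the minimal number $7$ of intervals. It has no connections. Let $\mathbb L$ be the lattice of the torus. Since the partial quotients are bounded, for $t\geq0$ we have
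\begin{equation}\label{e.lattice}
v\in\mathbb L\setminus\{0\},\quad|v_y|\leq e^t\quad\Longrightarrow\quad|v_x|\geq ce^{-t}.
\end{equation}
So the surfaces $M_t$, $t\geq0$, stay in a compact part of the stratum, and $\kappa(M)=0$. Their limits have no vertical saddle connections, hence have minimal vertical flows. By compactness, every vertical segment of length $C/\ell$ in $M$ meets every horizontal segment of length $\ell\leq1$.

The following facts hold for $T_1$, and also after a regular point is marked. Put $t(n)=-\log|I(n)|$. All return times to $I(n)$ are $\asymp e^{t(n)}$. So the loops $\gamma_\alpha(n)$ have bounded length in $M_{t(n)}$, and $\|B(n,n')\|\asymp e^{t(n')-t(n)}$. By \eqref{e.lengths} and the hitting property above,
\begin{equation}\label{e.yoccoz}
t(n_{i+1})=-\log\min_\alpha\lambda_\alpha(n_i)+O(1).
\end{equation}
Finally, each $\lambda_\alpha(n)$ is the horizontal holonomy of a path between marked points whose vertical holonomy is $O(e^{t(n)})$.

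For $T_1$, this and \eqref{e.lattice} give $\lambda_\alpha(n)\asymp e^{-t(n)}$. By \eqref{e.yoccoz}, $T_1$ has bounded type.

The representation $\C^\Omega$ of $\mathbb F$ is the sum of four pieces: the trivial representation, the character $a\mapsto-1$, $b\mapsto1$, and $\pi$ and $\bar\pi$. Accordingly, write a real class in $H^1(M\setminus\Sigma,\C)=H^1(\mathbb F,\C^\Omega)$ as
$$\chi=\alpha_-[dx]+\alpha_+[dy]+w,\qquad w=(w_0,w_1,\bar w_1)\in\R\times\C^2\times\C^2 .$$
The components of $w$ are the invariants $Z$ of constant cocycles. The component $w_0$ is not changed by any block. The classes with $\alpha_\pm=w_0=0$ form $H^{(0)}$, and $\Gamma_0=\{\alpha_+=0\}$.

At the start of block $n$ of an excursion, put $t=-\log|p_n|$. Up to conjugation, the current pair $(a,b)$ is represented by loops of bounded length on the torus at time $t$. By compactness, the quantity
\begin{equation}\label{e.norm}
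e^{-t}|\alpha_-|+e^t|\alpha_+|+|w_0|+|\rho_{n-1}w_1|
\end{equation}
is therefore comparable to $\|\chi\|_t$ on $H^1(M,\R)$. It is also comparable to $\|B(0,n')\chi\|$ whenever $t(n')=t+O(1)$.

By \eqref{e.sum}, $\|\rho_{n-1}\|=O(e^{t/2})$. This gives (b) with $\theta=1/2$. By \eqref{e.H0} it also gives $\varrho(M)\leq1$. Assertion (1) and Theorem \ref{t.A} with $r=1$ exclude $\varrho(M)<1$. This proves (2).

\subsection{The map $T_2$}
We mark a regular point, chosen so that the times $n_i$ skip the excursions. Take $T_1$ right-continuous. For large $k$, the hitting property lets us choose increasing integers $j_k=O(e^{t_k})$ with
$$e^{-t_{k+1}}\leq T_1^{j_{k+1}}(0)-T_1^{j_k}(0)\leq2e^{-t_{k+1}}.$$
Let $x_*=\lim T_1^{j_k}(0)$ and $x_k=x_*-T_1^{j_k}(0)$, so that $x_k\asymp e^{-t_{k+1}}$. By \eqref{e.lattice} and \eqref{e.times}, $T_1^{j_k}$ is a translation on $[0,x_k]$ for large $k$. Thus $T_1^{j_k}(x_k)=x_*$.

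The point $x_*$ is not on a separatrix. Otherwise $x_k$ would be the horizontal part of a lattice vector with vertical part $O(e^{t_k})$, against \eqref{e.lattice}. Let $T_2$ be $T_1$ with $x_*$ added to its singularities. It exchanges $8$ intervals and has no connections. Its suspension is $M$, with a new marked point just above $x_*$. Let $\varsigma_k$ be the path which follows the separatrix from $0$ to $T_1^{j_k}(0)$, then follows $I$ to $x_*$, and then goes up to this marked point. From now on, $B$, $t(n)$ and $n_i$ refer to $T_2$.

\begin{lemma}\label{l.skip}
Each $t(n_i)$ is within $O(1)$ of some $t_k$, and then $t(n_{i+1})\leq t_{k+1}+O(1)$.
\end{lemma}

\begin{proof}
Fix a large constant $C_1$. Suppose that $t=t(n)$ lies in $[t_k-C_1,t_{k+1}-C_1]$, with $k$ large. Modulo $\mathbb L$, the holonomy of a path between marked points is $0$ or that of $\pm\varsigma_k$. So $\lambda_\alpha(n)$ equals $v_x$ or $v_x\pm x_k$, for some $v\in\mathbb L$ with $v_y=O(e^t+e^{t_k})$. By \eqref{e.lattice},
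$$\lambda_\alpha(n)=x_k\qquad\text{or}\qquad\lambda_\alpha(n)\geq ce^{-\max(t,t_k)}.$$

Now suppose that $t\geq t_k+C_2$, with $C_2$ large. By \eqref{e.lattice}, the points $T_1^j(x_k)=T_1^j(0)+x_k$ with $0<j\leq j_k$ lie outside $I(n)$, while $x_k\in I(n)$. So $x_k$ is a singularity of $T_2(n)$, and $\min_\alpha\lambda_\alpha(n)\leq x_k$.

In all cases, $-\log\min_\alpha\lambda_\alpha(n)$ is $t_k+O(1)$ or $t_{k+1}+O(1)$. The lemma follows from \eqref{e.yoccoz}.
\end{proof}

Lemma \ref{l.skip} and \eqref{e.times} give condition (a) with exponent $\eta$.

Let $t(n_i)=t_k+O(1)$. Take an integral basis of $H_1(M,\Sigma)$ made of paths of bounded length in $M_{t_k}$. Adding $\varsigma_k$ gives an integral basis of $\Gamma(T_2)$. Its intersection numbers with the loops $\gamma_\alpha(n_i)$ form a bounded unimodular matrix, whose inverse is therefore bounded too. At the start of an excursion the matrix in \eqref{e.norm} is the identity. Hence
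\begin{equation}\label{e.norm2}
\big\|B(0,n_i)\big(\alpha_-[dx]+\alpha_+[dy]+w+\alpha_0\varsigma_k\big)\big\|\asymp e^{-t_k}|\alpha_-|+e^{t_k}|\alpha_+|+|w|+|\alpha_0| .
\end{equation}
It follows that $\Gamma_s=\R[dx]$ for every $\sigma\in(0,1)$, that $B_s$ is bounded, and that (d) holds.

The cycle $\varsigma_k-\varsigma_{k-1}$ has bounded length in $M_{t_k}$. By \eqref{e.norm2}, for $k<l$ the components of $\varsigma_l-\varsigma_k$ therefore satisfy
$$\alpha_-=O(e^{t_l}),\qquad\alpha_+=O(e^{-t_k}),\qquad w=O(l).$$
So $\|B_\flat(n_i,n_j)^{-1}\|=O(l)$ when $i\leq j$ and $t(n_j)=t_l+O(1)$. The sequence $t_l$ grows geometrically by \eqref{e.times}, so (c) holds.

Finally, write a fixed vector of $\Gamma_0$ in the form \eqref{e.norm2}. By the last display, $\alpha_-=O(e^{t_k})$, $w=O(k)$ and $\alpha_0=O(1)$. The classes $[dx]$ and $w$ have zero mean, and $\varsigma_k$ has integral $\pm x_k$. Zero mean thus forces $\alpha_+=O(x_k)$. Hence $\|B(0,n_i)|_{\Gamma_0}\|=O(k)$, and (b) holds for every $\theta<1$. This proves (3). \qed

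\end{document}
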